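\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\fpr}{\operatorname{fpr}}
\newcommand{\ord}{\operatorname{ord}}
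\newcommand{\meas}{\operatorname{meas}}

\title{Monodromy groups of rational maps from a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f:X\dashrightarrow Y$ be a dominant rational map between complex projective surfaces. We prove that every composition factor of its monodromy group is cyclic, alternating, $\PSL_2(p)$ for a prime $p$, or of order bounded in terms of $p_g(X)+q(X)$. This settles the Guralnick--Thompson problem in dimension two. All three infinite families occur for every $X$, and the last one comes only from multiplication by $p$ on a genus one fibration when $p$ is large. As a corollary, if a large simple group of Lie type acts faithfully on a surface, then no quotient by a proper subgroup is rational.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\C$.

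The \emph{monodromy group} of a generically finite dominant rational map $X\dashrightarrow Y$ is the Galois group of the normal closure of $\C(X)/\C(Y)$. If the target is fixed, every finite group occurs. Fixing the source is far more restrictive. For curves this is the content of the \textbf{Guralnick--Thompson conjecture} \cite{GT}:

\smallskip\noindent
\emph{For each $g$, only finitely many simple groups that are neither cyclic nor alternating are composition factors of monodromy groups of covers of $\PP^1$ by curves of genus $g$.}

\smallskip\noindent
Its proof was completed by Frohardt and Magaard \cite{FM01}, after work of Guralnick--Thompson, Aschbacher, Shih, Neubauer, Liebeck--Saxl \cite{LS} and Liebeck--Shalev \cite{LSh}. The statement concerns subfields of a function field in one variable, and it leads to the following problem in two variables.

\begin{problem}\label{prob}
Let $X$ be a projective surface, for instance $\PP^2$. Up to finitely many exceptions, which simple groups are composition factors of monodromy groups of dominant rational maps from $X$ to surfaces?
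\end{problem}

For curves, Neftin and Zieve \cite{NZ} have gone on to determine the indecomposable covers of bounded genus and large degree. For surfaces, Brivio and Pirola \cite{BP} realized all large alternating groups as monodromy groups of maps from any given $X$. We know of no earlier restriction on the composition factors for surfaces. The method for curves does not carry over directly. It uses the Riemann--Hurwitz formula to turn heavy ramification into large genus, whereas the ramification divisor on a resolution of a rational map can be entirely exceptional over $X$.

Our first main result solves Problem \ref{prob}. We put $h(X):=p_g(X)+q(X)$, computed on a smooth model.

\begin{theorem}\label{thm:main}
For every $h\ge 0$ there is a constant $C(h)$ such that the following hold for each projective surface $X$ with $h(X)\le h$.
\begin{enumerate}
\item Let $f:X\dashrightarrow Y$ be a dominant rational map to a surface. Then every composition factor of the monodromy group of $f$ is cyclic, alternating, isomorphic to $\PSL_2(p)$ for a prime $p$, or of order at most $C(h)$.
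\item Every simple group in these three infinite families is such a composition factor for some $f:X\dashrightarrow\PP^2$.
\end{enumerate}
\end{theorem}

The second main result explains the family $\PSL_2(p)$, which is absent for curves. A map is \emph{indecomposable} if its monodromy group is primitive.

\begin{theorem}\label{thm:prim}
Let $f:X\dashrightarrow Y$ be an indecomposable dominant rational map of surfaces with $h(X)\le h$, monodromy group $G$ and Galois closure $Z$. Suppose that $G$ has a composition factor $S$ of order $>C(h)$ which is neither cyclic nor alternating. Then:
\begin{enumerate}
\item $\deg f=p^2$ and $S\cong\PSL_2(p)$ for a prime $p$.
\item $Z$ has a $G$-equivariant genus one fibration, and the socle of $G$ acts on a general fibre as the group of translations by $p$-torsion points.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $G$ be a finite simple group of Lie type with $|G|>C(h)$, acting faithfully on a surface $Z$. Then $h(Z/G')>h$ for every proper subgroup $G'<G$. In particular, $Z/G'$ is not rational.
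\end{corollary}

\begin{remark}
$ $
\begin{enumerate}
\item No condition is imposed on the indeterminacy of $f$, on the singularities of its branch curve, or on the Kodaira dimension of $X$.
\item The proofs use the classification of finite simple groups and the theorem for curves. They give no explicit value of $C(h)$.
\end{enumerate}
\end{remark}

The hardest groups are the classical and affine groups over small fields, where an inertia element can fix half of the sheets. We treat them by applying the Hodge index theorem on the Galois closure (Proposition \ref{prop:key}), together with Langer's orbifold Bogomolov--Miyaoka--Yau inequality \cite{La}. These two kinds of inequality were combined earlier, for generic covers of the plane, by Kulikov \cite{Ku} and Nemirovski \cite{Ne}. We also use the boundedness results of Hacon--M\textsuperscript{c}Kernan--Xu \cite{HMX13,HMX14} and a theorem of Gachet--Liu--Moraga \cite{GLM}. Groups permuting the factors of a socle are handled by Hodge theory, with the random subset argument of Cameron--Neumann--Saxl \cite{CNS} and a genus estimate of Pakovich \cite{Pa}.

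\section{Preliminary results}

\begin{setup}\textbf{Terminology and Notation.}
We follow \cite{KM} for pairs and the minimal model program. The invariants $h(X)$, $\chi(X)=\chi(\cO_X)$ and $\vol(X)=\vol(K_X)$ always refer to a smooth model. If $X$ is of general type, the Bogomolov--Miyaoka--Yau and Noether inequalities give
\begin{equation}\label{eq:geo}
\vol(X)\le 9\chi(X)\le 9(h(X)+1),\qquad h(X)\le 5\vol(X).
\end{equation}
We write $L\preceq L'$ if $L'-L$ is pseudo-effective. If $L$ has positive intersection with some nef divisor, and $P,P'$ are nef, then
\begin{equation}\label{eq:vol}
\vol(L)\ge L^2,\qquad \vol(P-P')\ge P^2-2P\cdot P'.
\end{equation}

A \emph{cover} is a dominant rational map $f:X\dashrightarrow Y$ of surfaces. We denote its degree by $k$, its Galois closure by $\pi:Z\dashrightarrow Y$, and its monodromy group by $G$. The group $G$ acts on the set $\Omega$ of $k$ sheets. We give $\Omega$ the uniform probability measure, and $\fpr(g)$ is the measure of the fixed set of $g$.

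Once a normal model of $Y$ is chosen, $X$ and $Z$ denote its normalizations in their function fields, and $\widetilde X$ is a resolution of $X$. On normal surfaces we use Mumford's pullback and intersection numbers, and we omit birational pullbacks from the notation. A cover of a toroidal pair which is \'etale off the boundary is toroidal. In particular, the components lying over one smooth boundary curve are pairwise disjoint.

Most arguments concern sequences of covers indexed by $j$. We usually omit $j$, and we pass to subsequences freely. The symbols $O$, $o$ and the word ``bounded'' refer to $j\to\infty$.
\end{setup}

\begin{definition}\label{def:adm}
A sequence of transitive permutation groups of degree $k\to\infty$ is \emph{admissible} if the following hold for large $j$.
\begin{enumerate}
\item[(a)] $\fpr(g)\le 2/3$ for all $g\ne1$.
\item[(b)] For fixed $r$ and $\theta>0$, any $r$ elements with $\fpr\ge\theta$ generate a subgroup of bounded order.
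\item[(c)] Either $\max_{g\neq1}\fpr(g)\to0$, or the least degree of a nontrivial irreducible constituent of $\C[\Omega]$ tends to infinity.
\end{enumerate}
\end{definition}

We need the following known estimate. The size of the field is controlled by \cite{LS}, the actions other than subspace actions by \cite{LSh}, and the subspace actions by \cite{FM00}.

\begin{theorem}[Liebeck--Saxl, Liebeck--Shalev, Frohardt--Magaard]\label{thm:fpr}
Consider a sequence of almost simple primitive groups whose socles are of Lie type and of order tending to infinity. Then \textup{(a)} holds. Suppose that $g_j\ne1$ and that $\fpr(g_j)$ is bounded away from $0$. Then, for large $j$, the socle is classical over a field of bounded order, and $g_j$ is induced by a linear map of the natural module having an eigenspace of bounded codimension.
\end{theorem}

\begin{proposition}\label{prop:groups}
Let $G_j$ be primitive groups having composition factors $S_j$ of Lie type with $|S_j|\to\infty$. Assume that the socle $M$ of $G$ is abelian or a power of $S$.
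\begin{enumerate}
\item The groups $G$, and their subgroups of bounded index, are admissible and satisfy the second alternative in \textup{(c)}.
\item Let $1\ne N\lhd G$ have a bounded number of generators. After passing to a subsequence, subgroups of bounded index in $N$ are admissible.
\end{enumerate}
\end{proposition}

\begin{proof}
Properties (a) and (b) pass to subgroups, so we check them for $G$, using the O'Nan--Scott theorem.

Over a field of bounded order, take boundedly many invertible linear maps $g$ with $g-1$ of bounded rank. They generate a bounded group, because for every element $g'$ of this group, $g'-1$ kills one fixed subspace of bounded codimension and has image in one fixed subspace of bounded dimension. With Theorem \ref{thm:fpr} this settles the almost simple case. It also settles the affine case, since nonempty fixed sets are affine subspaces and $G$ acts linearly on $M\oplus\F_p$.

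Suppose that $G$ has the product action on $\Omega_1^\ell$ with almost simple components. An element moving a coordinate has $\fpr\le1/|\Omega_1|$, which tends to $0$. For the other elements, $\fpr$ is the product of the ratios of the coordinates. So $\fpr(g)\ge\theta$ allows only boundedly many nontrivial coordinates, each with $\fpr\ge\theta$. This gives (a) and (b).

In the remaining cases $M$ has a regular normal subgroup $M'$. An element $1\ne x\in M$ with a fixed point has $\fpr(x)=|M':C_{M'}(x)|^{-1}$, which tends to $0$ uniformly. Let $g\in G$ have $\fpr(g)\ge\theta$. The mean of $\fpr([g,x])$ over $x\in M$ is at least $\theta^2$, by transitivity. Hence $C_M(g)$ has bounded index in $M$, so it equals $M$ and $g=1$.

We turn to (c). Every nontrivial normal subgroup of $G$ is transitive, so every nontrivial constituent of $\C[\Omega]$ is faithful. Its degree tends to infinity by Jordan's theorem. By Frobenius reciprocity, a subgroup of bounded index inherits this property and is transitive. This proves (1).

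If $M$ is nonabelian, then $N$ contains a transitive power of $S$, and (2) follows in the same way. Let $M$ be an elementary abelian $p$-group, so that $M\le N$. If $p\to\infty$, then subgroups of bounded index in $N$ contain $M$, and $\fpr(g)\le1/p$ for $g\ne1$.

Let $p$ be bounded. It suffices to show that the lengths of the $N$-orbits on nontrivial characters of $M$ tend to infinity. Otherwise the characters with orbits of bounded length span the irreducible $G$-module $M^\vee$. The group $N$ has boundedly many subgroups of any given index, so $M=C_N(M)$ has bounded index in $N$. Then $M$ is boundedly generated and $k=|M|$ is bounded, a contradiction.
\end{proof}

\begin{setup}\label{set:D}
Let $Y$ be smooth, and let $\Delta=\sum\gamma$ be a union of components of the branch curve of a cover. Let $g_\gamma$ be the geometric genus of $\gamma$, and let $s_\gamma$ be the measure of the set of sheets moved by its inertia group. Put
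\[
\nu_\gamma:=2g_\gamma-2-K_Y\cdot\gamma,\qquad B:=\sum s_\gamma\gamma,\qquad D:=\sum e_C\,C .
\]
Here $C$ runs over the curves on $X$ above $\Delta$ whose ramification index $e_C$ is at least $2$. Thus $D\le f^*\Delta$ and $f_*D=kB$. If $\delta$ is the sum of the delta invariants of the singular points of $\Delta$, then $\Delta^2=\sum\nu_\gamma+2\delta$.
\end{setup}

\begin{lemma}\label{lem:ram}
$ $
\begin{enumerate}
\item Suppose that $\Delta$ has multiplicity at most $\mu$ everywhere, where $\mu\ge2$. Let $\Sigma$ be a smooth, possibly empty, curve disjoint from $\Delta$. Let $\widetilde\Sigma$ be the sum of the curves on $\widetilde X$ dominating its components. Then
$K_{\widetilde X}+\widetilde\Sigma\ge f^*(K_Y+\Sigma)+D/\mu$.
\item If $\Delta$ is the whole branch curve, then $D\cdot(D+f^*K_Y)\ge k\sum s_\gamma(2g_\gamma-2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $(Y,\Sigma+\Delta/\mu)$ is canonical. This gives (1) along the curves contracted to points of $Y$. Along the other curves, use $e-1\ge e/2$ for $e\ge2$.

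For (2), note that $D+f^*K_Y=K_X+D_{\rm red}$. Let $C\subset D$ lie over $\gamma$. By adjunction and Riemann--Hurwitz, the degree of this divisor on $C$ is at least $2g(C)-2\ge\deg(C/\gamma)(2g_\gamma-2)$. Multiply by $e_C$ and sum.
\end{proof}

Blow up points of the successive strict transforms of $\Delta$, as few as possible, until the strict transform is smooth and the total transform of the branch curve has normal crossings along it. For a centre $q$ of this process, let $\Delta_q$ be the germ of the strict transform at $q$, and let $m_q$ be its multiplicity. Then $2\delta=\sum m_q(m_q-1)$. We call $q$ \emph{regular} if there is a smooth germ $E$ at $q$ such that $\Delta_q\cdot E=m_q$ and the cover is \'etale near $q$ outside $\Delta_q\cup E$.

The next proposition says that the singularities of $\Delta$ force $D^2$ to be large.

\begin{proposition}[\textbf{Key Proposition}]\label{prop:key}
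$ $
\begin{enumerate}
\item If all centres are regular, then $D^2\ge k\sum s_\gamma\nu_\gamma$.
\item Consider a sequence of covers with admissible monodromy, where $\Delta$ has bounded multiplicities. Let $P$ be nef on $Y$, with $V:=P^2>0$ and $P\cdot\Delta=O(V)$. Assume that $\sum|\nu_\gamma|$ and the number of non-regular centres are $o(V)$. If $D^2\le o(kV)$, then $\delta=o(V)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\pi^*\Delta=\sum F_C$, where $F_C$ is a multiple of the prime divisor $C\subset Z$. For a $G$-equivariant map $C\mapsto\varphi(C)$ into a real orthogonal representation, put
\[
\mathcal Q(\varphi):=\frac1{|G|}\sum_{C,C'}\langle\varphi(C),\varphi(C')\rangle\,F_C\cdot F_{C'} .
\]
Over each centre $q$, choose a point $z$ on the corresponding model of $Z$. Its stabilizer $G_z$ permutes transitively the branches at $z$ above a given branch $\beta$ of $\Delta_q$. Let $\varphi_\beta$ be the value of $\varphi$ on one of them, let $\overline\varphi_\beta$ be its $G_z$-average, and let $\mu_\beta$ be the multiplicity of $\beta$.

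\begin{claim}\label{claim:blow}
Let $\varphi_\gamma$ be the value of $\varphi$ on a curve above $\gamma$. Then
\[
\mathcal Q(\varphi)\ge\sum_\gamma\|\varphi_\gamma\|^2\nu_\gamma+\sum_q\tau_q(\varphi),\qquad
\tau_q(\varphi):=\Big\|\sum_\beta\mu_\beta\overline\varphi_\beta\Big\|^2-\sum_\beta\mu_\beta\|\varphi_\beta\|^2 .
\]
\end{claim}

Let $L=\sum\varphi(C)F_C$, regarded one orthonormal coordinate at a time. Blow up $q$, and let $L'$ be the strict transform of $L$. Let $E_z$ be the part over $z$ of the pullback of the exceptional curve. Then $E_z^2=-|G_z|$ and $L'\cdot E_z=|G_z|\sum\mu_\beta\overline\varphi_\beta$. The intersection form on the curves over $z$ is negative definite, so Cauchy--Schwarz gives
\[
L^2\ge L'^2+\sum_z\frac{(L'\cdot E_z)^2}{|G_z|},
\]
where $z$ now runs over all points above $q$. Summed over the coordinates, the last term is $|G|\,\|\sum\mu_\beta\overline\varphi_\beta\|^2$. After all the blow-ups the curves $C$ are disjoint. Then $\mathcal Q(\varphi)$ has become $\sum\|\varphi_\gamma\|^2\widetilde\gamma^2$, where the strict transform $\widetilde\gamma$ satisfies $\widetilde\gamma^2=\nu_\gamma-\sum_q\operatorname{mult}_q\gamma$. This proves the claim.

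Let $q$ be regular, and put $m=m_q$. Near $q$, the complement of $\Delta_q\cup E$ is a bundle of $m$-punctured discs over a punctured disc. So $G_z$ has a normal subgroup $N_z$ generated by meridians $g_1,\dots,g_m$, of which $\mu_\beta$ belong to $\beta$. The group $G_z$ is generated by $N_z$ and one more element, which permutes the $g_a$ up to $N_z$-conjugacy. Let $U_a\subset\Omega$ be the support of $g_a$, and put
\[
\omega_q:=\sum_a\meas(U_a)-\meas\Big(\bigcup_aU_a\Big)\ge0 .
\]

First take $\varphi(C)=1_{U_C}\in L^2(\Omega)$, where $U_C$ is the support of the inertia group of $C$. The map $Z\to X$ belonging to a sheet $i$ pulls $D$ back to $\sum_{C:\,i\in U_C}F_C$. Hence $\mathcal Q(\varphi)=D^2/k$. Let $\overline n$ be the $G_z$-average of $\sum1_{U_a}$. The set $\bigcup U_a$ is $G_z$-invariant, so $\overline n\ge1$ on it and $\overline n=0$ elsewhere. Thus
\[
\tau_q(\varphi)=\int\overline n(\overline n-1)\ge\omega_q .
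\]
This proves (1).

In the situation of (2), the terms $\tau_q$ are bounded, so the non-regular centres contribute $o(V)$. We obtain
\begin{equation}\label{eq:omega}
\sum_{q\ \rm regular}\omega_q=o(V).
\end{equation}
If $\max_{g\ne1}\fpr(g)\to0$, then $\omega_q\ge1/2$ whenever $m_q\ge2$, and (2) follows. So we may assume the second alternative in (c).

For $U\subset\Omega$ put $u(U):=1_U-\meas(U)$. Now take $\varphi(C)=u(U_C)\otimes u(U_C)$.

\begin{claim}\label{claim:local}
At each regular centre, $\tau_q(\varphi)\ge m(m-1)/81-O(\sqrt{\omega_q})$.
\end{claim}

For $m=1$ we have $\tau_q=0$, and for $\omega_q\ge1/6$ there is nothing to prove. Let $m\ge2$ and $\omega_q<1/6$. By (a) every $U_a$ has measure at least $1/3$, hence at most $5/6$. By (b) the $g_a$ have bounded order.

Let $U_a'$ be the union of the $N_z$-orbits on which $g_a$ acts nontrivially and all other $g_b$ act trivially. These sets are disjoint, and $G_z$ permutes them. The set $U_a'$ contains every nontrivial cycle of $g_a$ that meets no other $U_b$, so $\meas(U_a\setminus U_a')=O(\omega_q)$. The tensor $\sum u(U_a')^{\otimes2}$ is therefore $G_z$-invariant and within $O(\sqrt{\omega_q})$ of $\sum u(U_a)^{\otimes2}$. It follows that
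\[
\tau_q(\varphi)=\sum_{a\ne b}\langle u(U_a'),u(U_b')\rangle^2+O(\sqrt{\omega_q}).
\]
Each scalar product here equals $-\meas(U_a')\meas(U_b')$. This proves the claim.

By Claims \ref{claim:blow} and \ref{claim:local}, \eqref{eq:omega} and Cauchy--Schwarz,
\begin{equation}\label{eq:lower}
\mathcal Q(\varphi)\ge\tfrac2{81}\delta-o(V)-o\big(\sqrt{\delta V}\big).
\end{equation}
On the other hand, the Hodge index theorem on $Z$, applied to each coordinate, gives
\[
\mathcal Q(\varphi)\le\frac{\|\Phi\|^2}V,\qquad \Phi:=\frac1{|G|}\sum_C(F_C\cdot\pi^*P)\,u(U_C)\otimes u(U_C).
\]
We view $\Phi$ as an operator on functions of mean zero. It is positive semidefinite, commutes with $G$, and has trace at most $P\cdot\Delta$. By (c), the dimensions of its eigenspaces tend to infinity. Hence $\|\Phi\|^2=o((P\cdot\Delta)^2)=o(V^2)$. Now \eqref{eq:lower} gives $\delta=o(V)$.
\end{proof}

\section{Lower bounds for volumes of covers}

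\begin{theorem}\label{thm:large}
Consider a sequence of covers with admissible monodromy. Assume that $Y$ is smooth, that $h(Y)$ is bounded, and that the branch curve $\Delta$ has simple normal crossings. Suppose that $\vol(K_Y+\Delta)\to\infty$, and that $K_Y+\varepsilon\Delta$ is pseudo-effective for positive numbers $\varepsilon=\varepsilon_j\to0$. Then $\vol(X)/k\to\infty$.
\end{theorem}

\begin{proof}
Suppose that $\vol(X)=O(k)$ along a subsequence. Put $t=1/40$ and $V:=\vol(K_Y+tB)$. Since $B\ge\Delta/3$, for large $j$ we have
\[
\tfrac t6(K_Y+\Delta)\preceq K_Y+tB,\qquad \tfrac t6\Delta\preceq K_Y+tB .
\]
In particular $V\to\infty$.

The curves contracted by the $(K_Y+tB)$-minimal model program have log discrepancy $>1-t$ on the minimal model. A $(-n)$-curve on a minimal resolution has log discrepancy at most $2/n$. So the minimal model has Du Val singularities. We replace $Y$ by its minimal resolution, and $\Delta$ by its image, which is again the branch curve. Writing $K=K_Y$, we have
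\[
K+tB=P+E,\qquad P\ \text{nef},\quad P^2=V,\quad 0\le E\le tB,
\]
where $E$ is supported on the exceptional $(-2)$-curves. Thus $K\cdot E=P\cdot E=0$. Since $(Y,tB-E)$ is klt, the multiplicities of $\Delta$ are at most $\mu:=6/t+2$. Pushing the pseudo-effectivity relations to the minimal model and pulling them back gives
\begin{equation}\label{eq:psef}
P\cdot\Delta=O(V),\qquad K+\varepsilon'P\succeq0,\qquad \varepsilon':=6\varepsilon/t .
\end{equation}

\begin{claim}\label{claim:test}
$(2f^*K+D)^2\le o(kV)$.
\end{claim}

By Lemma \ref{lem:ram}(1) and \eqref{eq:psef}, $(2f^*K+D)/\mu\preceq K_{\widetilde X}+\varepsilon'f^*P$. The right hand side has intersection $O(kV)$ with $f^*P$. Applying \eqref{eq:vol} to its positive part, we see that its volume is at most $\vol(X)+O(\varepsilon'kV)=o(kV)$. Moreover,
\[
(2f^*K+D)\cdot f^*P=k\big(2V+(1-2t)B\cdot P\big)>0 .
\]
The claim follows from \eqref{eq:vol}.

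Let $b=b_2(Y)$. Since $h(Y)$ is bounded, both $-K^2$ and the Euler number $e(Y)$ equal $b+O(1)$.

\begin{claim}\label{claim:rat}
At most $7b+o(V)$ components $\gamma$ have $g_\gamma=0$ and $K\cdot\gamma\le0$.
\end{claim}

Put $\lambda=\min(V^{1/3},\varepsilon'^{-1/2})$, so that $\lambda\to\infty$. Only $o(V)$ components have $P\cdot\gamma\ge\lambda$, and we discard them. By the Hodge index theorem, a sum of at most seven of the remaining curves has square $<1$, hence $\le0$. There are three kinds of curves to count.

The $(-1)$-curves are pairwise disjoint. Indeed, two that meet would have a nef sum of $K$-degree $-2$, contrary to \eqref{eq:psef}. So there are at most $b$ of them.

A $(-2)$-curve $\gamma$ meets at most four of the other $(-2)$-curves, since otherwise $(2\gamma+\gamma_1+\dots+\gamma_5)^2>0$. So a fifth of them can be chosen pairwise disjoint, and there are at most $5b$.

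The other curves have square zero. By \eqref{eq:psef} they satisfy $K\cdot\gamma=0$. They are pairwise disjoint, hence numerically proportional. Three or more such curves support fibres of a fibration \cite[Theorem 2.1]{To}, which here has genus one. Each of these fibres has positive Euler number. So there are at most $\max(2,e(Y))$ of them. This proves the claim.

\begin{claim}\label{claim:small}
The numbers $b$, $\sum|K\cdot\gamma|$ and $\sum|2g_\gamma-2|$ are $o(V)$.
\end{claim}

Put $c_\gamma=2K\cdot\gamma+2g_\gamma-2$. We have $tK\cdot B=K\cdot P-K^2$. So Lemma \ref{lem:ram}(2) and Claim \ref{claim:test} give
\begin{equation}\label{eq:first}
o(V)\ge4K^2+K\cdot B+\sum s_\gamma c_\gamma=40K\cdot P-36K^2+\sum s_\gamma c_\gamma .
\end{equation}
By \eqref{eq:psef}, $K\cdot P\ge-o(V)$, and $K\cdot\gamma\ge-\varepsilon'P\cdot\gamma$ for nef $\gamma$. A non-nef curve with $c_\gamma<0$ is a $(-1)$- or $(-2)$-curve. By Claim \ref{claim:rat}, the negative $c_\gamma$ therefore add up to at least $-28b-o(V)$.

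As $-36K^2=36b+O(1)$, it follows from \eqref{eq:first} that $b$, $|K\cdot P|$ and $\sum|c_\gamma|$ are $o(V)$. Hence $K\cdot B=o(V)$. The negative values of $K\cdot\gamma$ also add up to $o(V)$, and $s_\gamma\ge1/3$. Thus $\sum|K\cdot\gamma|=o(V)$, and the claim follows.

We now verify the hypotheses of Proposition \ref{prop:key}(2). By Claims \ref{claim:test} and \ref{claim:small}, $\sum|\nu_\gamma|=o(V)$ and $D^2\le o(kV)$. Also $2\delta=\Delta^2+o(V)=O(V)$, by the Hodge index theorem.

Fix a rational number $0<\alpha\le1/\mu$. The pair $(Y,\alpha\Delta)$ is log canonical, and $K+\alpha\Delta$ is big for large $j$. Langer's inequality \cite[Theorem 0.3]{La} states that
\[
(K+\alpha\Delta)^2\le3\Big(e(Y)+\alpha\sum(2g_\gamma-2)-\alpha\sum_x(m_x-r_x)+\frac{\alpha^2}4\sum_xm_x^2\Big).
\]
Here $x$ runs over the singular points of $\Delta$, with multiplicity $m_x$ and $r_x$ branches. Since $\sum m_x^2\le4\delta$, we get $\sum(m_x-r_x)\le\alpha\delta+o(V)$. As $\alpha$ is arbitrary,
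\[
\sum_x(m_x-r_x)=o(V).
\]
Call a centre a satellite point if it lies on two exceptional curves. A non-regular centre is either a satellite point, or a point where a branch is tangent to the exceptional curve. In the second case the next point of that branch is a satellite point. By the proximity relations, a branch of multiplicity $n$ has at most $n-1$ satellite points. So there are at most $2\sum(m_x-r_x)=o(V)$ non-regular centres.

Proposition \ref{prop:key}(2) now gives $\delta=o(V)$. But $B^2\le\sum s_\gamma^2\nu_\gamma+2\delta$ and $-E^2\le2t^2b$. Therefore
\[
V=(K+tB)^2-E^2\le2t^2\delta+o(V)=o(V),
\]
a contradiction.
\end{proof}

\section{Bounded branch curves and ruled targets}

The purpose of this section is to prove the following.

\begin{theorem}\label{thm:nobad}
There is no sequence of covers such that $h(X)$ is bounded, $Z$ is of general type, and the groups $G$ are as in Proposition \ref{prop:groups}.
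\end{theorem}

Until the end of the section we assume that such a sequence is given.

Let $\Pi$ be a finitely generated group with homomorphisms $\rho_j:\Pi\to G_j$. After passing to a subsequence, we may assume two things for each $x\in\Pi$. The limit $\phi(x):=\lim\fpr(\rho_j(x))$ exists, and $\rho_j(x)$ is eventually trivial or eventually nontrivial. Let $\Lambda\lhd\Pi$ be generated by the elements with $\phi(x)>0$, and put $Q:=\Pi/\Lambda$.

\begin{lemma}\label{lem:limit}
Let $\Gamma\le\Pi$ be finitely generated, with finite image in $Q$. If $\rho_j(\Gamma)$ is normalized by a subgroup of bounded index in $G_j$, then $\rho_j(\Gamma)=1$ for large $j$.
\end{lemma}

\begin{proof}
The group $\Gamma\cap\Lambda$ is finitely generated, so $\rho_j(\Gamma)$ is bounded by property (b). Its normal closure in $G_j$ is generated by a bounded, conjugation invariant set of elements of bounded order. By Dietzmann's lemma this closure is bounded. It is therefore intransitive, hence trivial.
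\end{proof}

\begin{proposition}\label{prop:bounded}
Choose smooth models $Y$ and reduced simple normal crossing curves $\Delta$ containing the branch curves. Then $\vol(K_Y+\Delta)\to\infty$.
\end{proposition}

\begin{proof}
The volumes are positive, since $Z$ is of general type. Suppose that they are bounded. Then the pairs are log birationally bounded, by \cite[Theorem 1.3]{HMX14} and \cite[Theorem 3.1]{HMX13}. After changing models and enlarging $\Delta$, we may assume that they are fibres of one log smooth family over a connected base. Covers and their toroidal resolutions deform along such a family, preserving $G$, $h(X)$ and $\vol(Z)$. So we may assume that $(Y,\Delta)$ is independent of $j$. We apply the construction above to $\Pi=\pi_1(Y\setminus\Delta)$.

The local fundamental group at a node of $\Delta$ is $\mathbb Z^2$. Let $L$ be the kernel of its map to $Q$. If $L$ has rank two, subdivide the positive quadrant into cones spanned by bases of $L$. If $L$ has rank one and meets the interior of the quadrant, subdivide along $L$. These subdivisions define a toroidal model $(Y^\flat,\Delta^\flat)$.

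For a component $\gamma$ of $\Delta^\flat$, let $v_\gamma$ be the primitive vector of its ray. Let $x_\gamma$ be its meridian, and let $m_\gamma\le\infty$ be the order of $x_\gamma$ in $Q$. Put
\[
\Delta_0:=\sum(1-1/m_\gamma)\gamma,\qquad K_0:=K_{Y^\flat}+\Delta_0 .
\]
The log discrepancy function $a$ of this log canonical pair is linear on each cone, with $a(v_\gamma)=1/m_\gamma$. A nonzero integral vector $w$ in a cone defines $x_w\in\Pi$ up to conjugacy. By construction,
\begin{equation}\label{eq:gap}
x_w\in\Lambda\quad\Longrightarrow\quad a(w)\ge2\ \text{ or }\ w=m_\gamma v_\gamma\text{ for some }\gamma .
\end{equation}

\begin{claim}\label{claim:kod}
$K_0$ has Iitaka dimension at most $0$.
\end{claim}

Suppose not, and let $P_0\not\equiv0$ be the positive part of $K_0$. Let $\Delta_1$ be the sum of the $\gamma$ for which $m_\gamma<\infty$ and $\rho_j(x_\gamma^{m_\gamma})$ is eventually nontrivial. The pullback of $K_0+\Delta_1$ is at least $K_Z$, so $K_0+\Delta_1$ is big. Hence $P_0^2+P_0\cdot\Delta_1>0$.

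If $P_0^2>0$, put $D'=0$. Otherwise choose $\gamma\subset\Delta_1$ with $P_0\cdot\gamma>0$, and let $D'$ be the part of $f^*\gamma$ with ramification indices $\ge2m_\gamma$. For a fixed $e$ not divisible by $m_\gamma$, the cycles of $\rho_j(x_\gamma)$ of length $e$ contain $o(k)$ sheets. So property (a), applied to $\rho_j(x_\gamma^{m_\gamma})$, gives $f_*D'\ge(1/3-o(1))k\gamma$. Also $D'^2=f_*D'\cdot\gamma=O(k)$.

In both cases we can choose a small $\sigma>0$ and then a small $\theta>0$, independent of $j$, such that
\[
\Theta:=f^*(P_0-\theta\Delta^\flat)+\sigma D'
\]
has square at least $ck$, and degree at least $ck$ against the pullback of a fixed ample divisor. Here $c>0$ is a constant. In the second case we also require $\sigma\le1/(2m_\gamma)$.

Take $\widetilde X$ toroidal. Each boundary curve $C$ of $\widetilde X$ determines an integral vector $w$ in a cone of $Y^\flat$. The divisor $K_{\widetilde X}-\Theta$ has nonnegative coefficients off the boundary, and its coefficient along $C$ is at least
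\[
a(w)+\theta\ord_w\Delta^\flat-\sigma\ord_CD'-1,\qquad\text{where }\sigma\ord_CD'\le a(w)/2 .
\]
If $x_w\in\Lambda$, this is nonnegative by \eqref{eq:gap}, because a curve with $w=m_{\gamma'}v_{\gamma'}$ does not occur in $D'$. In general it is at least $\theta\ord_w\Delta^\flat-1$. So it can be negative only for $w$ in a fixed finite set of vectors with $x_w\notin\Lambda$.

Extract the rays of these vectors on a fixed toroidal model of $Y$. On the corresponding model of $X$, let $R$ be the sum of the curves belonging to these vectors. Then $K_{\widetilde X}\ge\Theta-R$. The sheets belonging to such a curve are fixed by $\rho_j(x_w)$, so $R$ involves $o(k)$ sheets. Components over one boundary curve are disjoint, so the projection formula gives $R^2=o(k)$ and $R\cdot\Theta=o(k)$. By \eqref{eq:vol}, $\vol(X)\ge ck-o(k)$. This contradicts \eqref{eq:geo} and proves the claim.

Run the minimal model program for $(Y^\flat,\Delta_0)$. Suppose that it ends with a fibration over a curve. On a general fibre we have $\sum(1-1/m_\gamma)<2$, so the fundamental group of the punctured fibre has finite image in $Q$. Its image in $\Pi$ is normal. By Lemma \ref{lem:limit} the fibres lift to $Z$, which is impossible.

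So the program ends with a log canonical pair that is Fano or, by Claim \ref{claim:kod} and abundance, Calabi--Yau. The orbifold fundamental group $\Pi'$ of the smooth locus of such a surface pair is finitely generated and virtually nilpotent \cite[Theorem A and the remark following it]{GLM}. It surjects onto $Q$, and $Q$ is infinite by Lemma \ref{lem:limit}. Hence there are decreasing normal subgroups $\Pi_r\lhd\Pi$ of finite index with $\bigcap\Pi_r=\Lambda$ and $|\Pi:\Pi_r|\to\infty$.

Let $Y_r\to Y$ be a smooth toroidal model of the cover defined by $\Pi_r$. Its ramification indices over $Y^\flat$ divide the $m_\gamma$, so $p_g(Y_r)\le1$ by Claim \ref{claim:kod}. For the same reason $\pi_1(Y_r)$ is a quotient of a subgroup of $\Pi'$, so $q(Y_r)$ is bounded.

Let $X_{j,r}\to Y_r$ be the pullback of $f_j$. For $j$ large with respect to $r$, it is connected by Proposition \ref{prop:groups}, and its branch curve $\Delta_r$ does not depend on $j$. By \cite[Theorem 1.1]{HMX13}, $\vol(Z)\ge c_0|G|$ for an absolute constant $c_0>0$. It follows that
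\[
\vol(K_{Y_r}+\Delta_r)\ge c_0|\Pi:\Pi_r|\longrightarrow\infty .
\]

\begin{claim}\label{claim:eps}
Given $\varepsilon>0$, the divisor $K_{Y_r}+\varepsilon\Delta_r$ is pseudo-effective for all large $r$.
\end{claim}

Suppose that this fails for infinitely many $r$. By Lemma \ref{lem:ruling} below, these $Y_r$ have pencils of rational curves $F_r$ carrying at most $n_0$ branch points, with $n_0$ independent of $r$.

Let $H$ be ample on $Y$, and let $P_Z$ be the positive part of the canonical divisor of a resolution of $Z$. We have $P_Z^2\ge c_0|G|$ and $P_Z\cdot\pi^*H=O(|G|)$. By \eqref{eq:vol}, $P_Z-c_1\pi^*H$ is big for a constant $c_1>0$. Intersect it with the moving curves above $F_r$ and apply Riemann--Hurwitz. This gives $c_1H\cdot F_r\le n_0-2$.

So the maps $F_r\to Y$ form a bounded family. Hence the images $\Gamma_r\le\Pi$ of the fundamental groups of the punctured curves lie in finitely many conjugacy classes. One class occurs infinitely often, and it lies in $\bigcap\Pi_r=\Lambda$. Fix $r$ with $\Gamma_r\le\Lambda$. Since $\Gamma_r\lhd\Pi_r$, Lemma \ref{lem:limit} shows that the curves $F_r$ lift to $Z$ for large $j$. This contradiction proves the claim.

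\begin{claim}\label{claim:chi}
For fixed $r$, we have $\chi(X_{j,r})=o(k)$.
\end{claim}

Let $W\to Y$ be the finite cover given by a finite $\Pi$-set. It has rational singularities, and the direct image of $\cO_W$ is the Deligne extension whose residues have eigenvalues in $[0,1)$. Apply Riemann--Roch and the residue formula for Chern classes \cite[Appendix B]{EV}. They express $\chi(W)/\deg(W/Y)$ as a fixed linear combination of $1$ and of the means of $\xi$, $\xi^2$ and $\xi\xi'$. Here $\xi$ runs over the residue eigenvalues along a component of $\Delta$, and $(\xi,\xi')$ over the joint eigenvalues at a node.

The Fourier coefficients of these eigenvalue distributions are values of the normalized permutation character. For any permutation and any $\theta>0$, the proportion of $\xi$ in $(1-\theta,1)$ is at most $\theta$. So the means depend continuously on the normalized character, despite the jump of $\xi$ at $0\in\mathbb R/\mathbb Z$.

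The normalized characters of $\Omega_j$ and $\Omega_j\times\Pi/\Pi_r$ both converge to $\phi$, because $\phi$ vanishes outside $\Lambda\le\Pi_r$. As $\chi(X_j)/k\to0$, the claim follows.

Finally choose $j=j(r)$ growing fast enough. The covers $X_{j,r}\to Y_r$ then satisfy the hypotheses of Theorem \ref{thm:large}, by Proposition \ref{prop:groups}(1) and Claim \ref{claim:eps}. But Claim \ref{claim:chi} and \eqref{eq:geo} give $\vol(X_{j,r})\le k$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:ruling}
Let a cover of a smooth surface $Y$ have simple normal crossing branch curve $\Delta$. Suppose that $K_Y+\varepsilon\Delta$ is not pseudo-effective. Then a model of $Y$ has a ruling whose general fibre carries at most $n_0(\varepsilon)$ branch points.
\end{lemma}

\begin{proof}
We may assume $\varepsilon\le1/3$. As in the proof of Theorem \ref{thm:large}, the $(K_Y+\varepsilon\Delta)$-minimal model program produces only Du Val singularities. If it ends with a ruling, then $\Delta\cdot F<2/\varepsilon$ on a general fibre $F$. Otherwise it ends with a Du Val del Pezzo surface on which $-K-\varepsilon\Delta$ is ample. The minimal resolutions of these surfaces form a bounded family. So they have pencils of rational curves of bounded anticanonical degree, meeting the $(-2)$-curves in boundedly many points. Such a pencil has the required property.
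\end{proof}

\begin{proposition}\label{prop:ruled}
There is no subsequence along which $Y$ has a ruling $Y\to T$ whose general fibre carries a bounded number of branch points.
\end{proposition}

\begin{proof}
Suppose otherwise. We may assume that there are exactly $n$ branch points $p_1,\dots,p_n$, and $n\ge3$ because $Z$ is of general type. The monodromy group $N$ of a general fibre is a nontrivial normal subgroup of $G$. So $X\to T$ has connected fibres, of genus $g\le nk$. The genus of $T$ is at most $q(X)$. The degree of the Hodge bundle of $X\to T$ is
\begin{equation}\label{eq:hodge}
\chi_{X/T}=\chi(X)-(g-1)(g(T)-1)=O(k).
\end{equation}

Now let $\Pi=\langle x_1,\dots,x_n\mid x_1\cdots x_n\rangle$ be the fundamental group of the punctured fibre, and let $m_i$ be the order of $x_i$ in $Q$. By Lemma \ref{lem:limit}, $Q$ is infinite, so $\sum(1-1/m_i)\ge2$. The Fuchsian or Euclidean group with these periods has a torsion free normal subgroup of some finite index $r$. It defines a Galois cover $F'\to\PP^1$ of fixed topological type, with ramification index $m_i$ over $p_i$ whenever $m_i<\infty$.

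Let $\Sigma\subset F'$ be the preimage of the $p_i$ with $m_i=\infty$. Let $\Delta'\subset F'$ be the preimage of those with $m_i<\infty$ and $\rho_j(x_i^{m_i})\ne1$. The pulled back cover $X'\to F'$ is branched at every point of $\Delta'$, and is \'etale outside $\Sigma\cup\Delta'$. Its monodromy is admissible by Proposition \ref{prop:groups}(2). We have
\[
\deg(K_{F'}+\Sigma)\ge0,\qquad\deg(K_{F'}+\Sigma+\Delta')>0,
\]
the latter because $Z$ is of general type.

Make a base change $T'\to T$ of degree $d$, over which these curves, their Galois closures and all points above the $p_i$ are defined and have semistable reduction. For a stable pointed curve $(C,\cE)$ over $\C(T')$, let $d\cdot\kappa(C,\cE)$ be the square of the relative log canonical divisor of its stable model. It equals the volume of this divisor on any smooth model dominating the stable one. We normalize the degrees $\psi_x$ of the cotangent lines by $d$ as well. We use the following standard facts \cite{ACG}.
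\begin{enumerate}
\item[(i)] The class $\kappa$ is ample on the moduli space of stable pointed curves.
\item[(ii)] Adding a marked point $x$ increases $\kappa$ by $\psi_x\ge0$, and does not decrease any other $\psi_y$.
\item[(iii)] For a cover \'etale outside the marked points, with all their preimages marked, $\kappa$ is multiplied by the degree and $\psi$ is divided by the ramification index.
\end{enumerate}

\begin{claim}\label{claim:height}
We have $g\ge ck$ for a constant $c>0$, and $\kappa_0:=\kappa(\PP^1,\sum p_i)$ is bounded.
\end{claim}

On the generic fibre of $X\to T$, let $\cE$ be the set of points above the $p_i$ whose ramification index is not a multiple of $m_i$. This includes all points above $p_i$ if $m_i=\infty$. Cycles of any fixed such length contain $o(k)$ sheets, and there are at most $k/e$ cycles of length $\ge e$. So $|\cE|=o(k)$.

The cover $X'\to X$ of generic fibres is \'etale outside $\cE$. The preimage $\Sigma'\subset X'$ of $\Sigma$ lies over $\cE$. By Riemann--Hurwitz and (a),
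\[
r(2g-2+|\cE|)\ge\deg(K_{X'}+\Sigma')\ge k\big(\deg(K_{F'}+\Sigma)+|\Delta'|/6\big).
\]
This gives the first assertion. By (i)--(iii), Noether's formula and \eqref{eq:hodge},
\begin{equation}\label{eq:upper}
\kappa(X',\Sigma')\le r\kappa(X,\cE)\le r\big(12\chi_{X/T}+|\cE|\max_i\psi_{p_i}\big)=O(k)+o(k)\kappa_0 .
\end{equation}

Suppose that $\kappa_0\to\infty$. The pointed curves $(F',\Sigma+\Delta')$ define a map from a fixed finite cover of $M_{0,n}$ to a moduli space. This map is quasi-finite, because the Galois group lies in the finite automorphism group of $F'\setminus(\Sigma\cup\Delta')$. So, on a normal compactification to which the maps extend, a large multiple of the pullback of $\kappa$, minus the class of $\kappa_0$, has no base points in the interior. Hence
\begin{equation}\label{eq:compare}
\kappa(F',\Sigma+\Delta')\ge c'\kappa_0\qquad\text{for a constant }c'>0 .
\end{equation}

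Take a smooth semistable model $Y'\to T'$ of $(F',\Sigma)$ on which $K:=K_{Y'/T'}+\Sigma$ is nef. Blow up points of $\Sigma\cap\Delta'$ until these curves are disjoint; this only pulls $K$ back. We use the notation of \ref{set:D} for $f':X'\to Y'$ and $\Delta'$. The components of $\Delta'$ are sections, so $\nu_\gamma=\gamma^2=-K\cdot\gamma$. Every centre is regular, with the fibre as the germ $E$. The divisor $P:=K+\Delta'$ is nef, and
\[
V:=P^2=K^2+K\cdot\Delta'+2\delta\ge d\,\kappa(F',\Sigma+\Delta')>0,\qquad P\cdot\Delta'=2\delta\le V .
\]
Put $\mu=rn$. Lemma \ref{lem:ram}(1) and \eqref{eq:vol} give
\[
\frac{d\,\kappa(X',\Sigma')}k\ge\frac{(f'^*K+D/\mu)^2}k=K^2+\frac2\mu K\cdot B+\frac{D^2}{k\mu^2} .
\]
By Proposition \ref{prop:key}(1), $D^2\ge-kK\cdot B$. Suppose that the left hand side is $o(V)$ along a subsequence. Then $K^2$ and $K\cdot\Delta'$ are $o(V)$, and $D^2\le o(kV)$. Proposition \ref{prop:key}(2) gives $\delta=o(V)$, contrary to the formula for $V$.

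So \eqref{eq:compare} yields $\kappa(X',\Sigma')\ge c''k\kappa_0$ for a constant $c''>0$. This contradicts \eqref{eq:upper} and proves the claim.

We return to the proof of the proposition. By Claim \ref{claim:height} and (i), the stable limit of $(\PP^1,\sum p_i)$ is singular at only boundedly many points of $T$. Near any other point, the map $X\to Y$ acquires good reduction after a cyclic base change.

Suppose that the cyclic group acts nontrivially on the special fibre of $X$. The quotient curve has genus at most $(g+1)/2$. So the fibre of the relatively minimal model over $T$ has first Betti number at most $g+1$, and its Euler number exceeds $2-2g$ by at least $g-1$. The sum of these excesses is at most $12\chi_{X/T}=O(g)$. Hence this happens at boundedly many points. At the remaining points the cyclic group acts trivially on both special fibres, and the good reduction descends.

Thus we can remove a bounded number $s\ge3$ of points from $T$ so that, over the rest, $Y$ is birational to a $\PP^1$-bundle and the cover is \'etale outside an \'etale multisection of degree $n$. A simple normal crossing compactification of the complement of this multisection has log canonical volume
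\[
\kappa_0+2(n-2)(2g(T)-2+s).
\]
This is bounded, contrary to Proposition \ref{prop:bounded}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:nobad}}]
Choose smooth models on which the branch curve $\Delta$ has simple normal crossings. By Proposition \ref{prop:bounded}, $\vol(K_Y+\Delta)\to\infty$. By Lemma \ref{lem:ruling} and Proposition \ref{prop:ruled}, $K_Y+\varepsilon_j\Delta$ is pseudo-effective for some $\varepsilon_j\to0$. Also $h(Y)\le h(X)$. Theorem \ref{thm:large} gives $\vol(X)\to\infty$, which contradicts \eqref{eq:geo}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:prim}}

We use three facts on permutation groups.
\begin{enumerate}
\item[(G1)] A composition factor of a transitive group with a block system is a composition factor of the action on the set of blocks, or of the action of a block stabilizer on its block.
\item[(G2)] In a primitive group of degree $\ell$ not containing $A_\ell$, every nonidentity element moves at least $c\sqrt\ell$ points, for an absolute constant $c>0$ \cite{LS}.
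\item[(G3)] A primitive group of large degree $\ell$ has order less than $\ell^{1+\log_2\ell}$, unless it lies between $A_r^b$ and $S_r\wr S_b$ with $\ell=\binom rs^b$ \cite[Theorem 1.1]{Ma}.
\end{enumerate}

\begin{lemma}\label{lem:special}
Let a finite group act faithfully on a surface that is not of general type. If the group has a nonabelian composition factor of sufficiently large order, then the surface has an equivariant fibration by curves of genus $\le1$ over a curve of genus $\ge2$.
\end{lemma}

\begin{proof}
A finite group acting faithfully on a rational surface has an abelian normal subgroup of bounded index \cite{Se}. The action on cohomology gives the same conclusion for K3, Enriques and abelian surfaces. For the other surfaces, use the Albanese or Iitaka fibration. A finite group acting faithfully on a curve of genus $\le1$ has no nonabelian composition factor other than $A_5$. So the base has genus $\ge2$.
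\end{proof}

\begin{proposition}\label{prop:wreath}
Let $f$ be an indecomposable cover with $h(X)-h(Y)\le h$. Let $M=S_0^n$ be a nonabelian minimal normal subgroup of $G$. Suppose that the action of $G$ on the $n$ simple factors has a composition factor $S$ that is neither cyclic nor alternating. Then $|S|$ is bounded in terms of $h$.
\end{proposition}

\begin{proof}
Take a smooth $G$-model of $Z$, and put $\mathbf H=H^1(\cO_Z)\oplus H^2(\cO_Z)$. Then
\[
h(X)-h(Y)=\dim\operatorname{Hom}_G(\C[\Omega]_0,\mathbf H),
\]
where the subscript denotes functions of mean zero. Suppose that $|S|\to\infty$ along a sequence. For each $S$, choose an example with $n$ minimal.

By the O'Nan--Scott theorem there is a decomposition $M=M_1\times\dots\times M_\ell$, with $\ell\ge2$, whose factors are permuted by $G$ through a primitive group $\overline G=G/G_0$, and one of two cases occurs. Either $\Omega=\prod\Omega_i$, with $M_i$ transitive on $\Omega_i$. Or $M_i=S_0$ and $\Omega=S_0^\ell/\mathrm{diag}$.

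We check that $S$ is a composition factor of $\overline G$. This is clear in the second case. In the first case, $\C[\Omega]_0$ contains the representation induced from $\C[\Omega_1]_0$ by the normalizer of $M_1$. So a primitive quotient of $\Omega_1$ under this normalizer defines a cover that again satisfies our bound, with minimal normal subgroup $M_1$. The assertion follows from (G1) and the minimality of $n$.

Thus $\ell\to\infty$. In the exceptional case of (G3), $S$ is a section of $S_b$, so $b\ge5$. In all cases $\log|\overline G|=o(\sqrt\ell)$.

For $I\subset\{1,\dots,\ell\}$, let $\Omega_I$ be the set of orbits of $\prod_{i\notin I}M_i$ on $\Omega$. It is a transitive $G_0$-set, and defines a cover $X_I$ of $X_\emptyset=Z/G_0$. There is $m\ge5$ such that, for nonempty $I$, we have $|\Omega_I|=m^{|I|}$ in the first case and $|\Omega_I|=m^{|I|-1}$ in the second.

\begin{claim}\label{claim:growth}
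There are a submodule $\mathbf H'\subset\mathbf H$ and numbers $w(I)\ge1$, defined for $|I|\ge10$, such that $w(I)\ge5^{|I\setminus I'|}w(I')$ for $I'\subset I$, and
\[
w(I)/9-1\le a(I):=\dim\operatorname{Hom}_{G_0}(\C[\Omega_I],\mathbf H')\le5w(I).
\]
\end{claim}

If all these $X_I$ are of general type, take $\mathbf H'=\mathbf H$ and $w(I)=\vol(X_I)$, and use \eqref{eq:geo}. So we may assume that $X_\emptyset$ is not of general type. Lemma \ref{lem:special} gives a $\overline G$-equivariant fibration $X_\emptyset\to T$ with $g(T)\ge2$, whose general fibre $F$ has genus $\le1$. Let $Z\to T_Z\to T$ be the Stein factorization, and let $N$ be the kernel of the action of $G$ on $T_Z$.

If $N=1$, then $\Omega_I$ defines a connected cover $T_I\to T$ dominated by $T_Z$. We take $\mathbf H'=H^1(\cO_{T_Z})$ and $w(I)=2g(T_I)-2$.

If $N\ne1$, then $N$ contains a minimal normal subgroup of $G$. This is either $M$, or the regular group $C_G(M)\cong M$. In both cases the fibre $C_I\to F$ of $X_I$ is connected. Write $I=I_1\sqcup I_2$ with $|I_1|=3$. The group $\Gamma$ of the Galois closure $\widehat C$ of $C_{I_1}\to F$ contains $S_0^2$, so $g(\widehat C)\ge2$.

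Suppose that $g(C_I)\le1$. We argue as in \cite{Pa}. The normalization of $C_{I_1}\times_FC_{I_2}$ is dominated by $C_I$. So its map to $C_{I_2}$, of degree at most $m^3$, has at most $2m^3$ branch points. The normalization $W$ of $\widehat C\times_FC_{I_2}$ has the same branch points over $C_{I_2}$. Hurwitz's bound gives
\[
|\Omega_{I_2}|\,|\Gamma|/42\le-e(W)\le2m^3|\Gamma| .
\]
But $|\Omega_{I_2}|\ge m^6>84m^3$. Hence $g(C_I)\ge2$, and $X_I$ is of general type. This proves the claim.

Write $\C[\Omega]=\bigoplus_JW_J$, where $W_J$ is the sum of the $M$-constituents on which exactly the $M_i$ with $i\in J$ act nontrivially. Then $\C[\Omega_I]=\bigoplus_{J\subset I}W_J$. Put $a_J=\dim\operatorname{Hom}_{G_0}(W_J,\mathbf H')$. If $J$ has trivial stabilizer in $\overline G$, then by Frobenius reciprocity its orbit contributes at least $a_J$ to $h(X)-h(Y)$. Any other $J\subset I$ lies in $I\cap\tau I$ for some $1\ne\tau\in\overline G$. Therefore
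\begin{equation}\label{eq:regular}
|\overline G|\,h\ge a(I)-\sum_{\tau\ne1}\ \sum_{J\subset I\cap\tau I}a_J .
\end{equation}

Choose $I$ uniformly at random, as in \cite{CNS}. By (G2), each $\tau\ne1$ has at least $c\sqrt\ell/3$ disjoint pairs $\{i,\tau i\}$. Each pair independently contributes an element to $I\setminus\tau I$ with probability at least $1/4$. Since $\log|\overline G|=o(\sqrt\ell)$, Chernoff's bound gives a set $I$ with
\[
|I|\ge\ell/3,\qquad|I\setminus\tau I|\ge u:=\lfloor c'\sqrt\ell\rfloor\quad\text{for all }\tau\ne1,
\]
where $c'>0$ is an absolute constant. Enlarge each $I\cap\tau I$ to a subset of $I$ of size $|I|-u$. Claim \ref{claim:growth} and \eqref{eq:regular} give
\[
|\overline G|\,h\ge w(I)\big(\tfrac19-5^{1-u}|\overline G|\big)-1,\qquad w(I)\ge5^u .
\]
This is impossible, because $5^u/|\overline G|\to\infty$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:prim}}]
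Take a sequence of counterexamples with $|S|\to\infty$. By the classification, we may assume that $S$ is of Lie type.

Suppose that the socle of $G$ is neither abelian nor a power of $S$. Outer automorphism groups of simple groups are solvable. So $S$ is a composition factor of the action on the simple factors of a minimal normal subgroup, contrary to Proposition \ref{prop:wreath}. Thus $G$ is as in Proposition \ref{prop:groups}. By Theorem \ref{thm:nobad}, we may assume that $Z$ is not of general type. Let $Z\to T$ be the fibration of Lemma \ref{lem:special}, and let $N$ be the kernel of the action of $G$ on $T$.

Suppose that $N=1$, and let $G_1$ be a point stabilizer. Then $G$ is the monodromy group of $T/G_1\to T/G$, and $g(T/G_1)\le h$. If $T/G$ is rational, the theorem for curves \cite{FM01} bounds $|S|$. If $g(T/G)\ge2$, then $k$ is bounded. If $g(T/G)=1$, the cover is ramified, since $G$ is nonabelian. An inertia element then moves at most $4h$ sheets, and (G2) bounds $k$. Each case is a contradiction.

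So $N\ne1$, and a minimal normal subgroup $M$ of $G$ acts faithfully on a general fibre of $Z\to T$. It is transitive on $\Omega$, so $|M|\to\infty$. It is not cyclic, because $G$ is not solvable. As the fibre has genus $\le1$, the only possibility is that the fibre has genus one and $M=(\mathbb Z/p)^2$ acts by translations. Then $M$ is the socle, $k=p^2$, and $G/M\le\GL_2(\F_p)$. Dickson's list of subgroups gives $S\cong\PSL_2(p)$. So these covers are not counterexamples.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main} and Corollary \ref{cor}}]
Factor $f$ into indecomposable covers. Their sources are dominated by $X$, so they satisfy $p_g+q\le h$. Theorem \ref{thm:main}(1) follows from (G1) and Theorem \ref{thm:prim}.

For (2), it suffices to realize each group by a rational self-map of $\PP^2$. Indeed, after composing with a cover $X\dashrightarrow\PP^2$, the monodromy group of the self-map is a quotient of that of the composite. Cyclic and alternating groups arise from maps $(x,y)\mapsto(\varphi(x),y)$. The elliptic surface $y^2=x^3+x+t$ over the $t$-line has function field $\C(x,y)$. The vanishing cycles of its two nodal fibres meet once, so its monodromy is $\SL_2(\mathbb Z)$. Fibrewise multiplication by $p$ is thus a rational self-map of $\PP^2$ with monodromy group $\F_p^2\rtimes\SL_2(\F_p)$.

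For the corollary, we may take $C(h)$ so large that $G$ is not alternating. Choose a maximal subgroup $G''\ge G'$. The cover $Z/G''\to Z/G$ is indecomposable, and its monodromy group $G$ has nonabelian socle. Theorem \ref{thm:prim} gives $h(Z/G')\ge h(Z/G'')>h$.
\end{proof}

\section{An example and a conjecture in higher dimension}

The list in Theorem \ref{thm:main} must grow with the dimension.

\begin{example}
Let $g\ge2$, and consider the curves
\[
y^2=x^{2g+1}+a_{g-1}x^{g-1}+\dots+a_0 .
\]
Exactly one of them passes through $g$ general points of the plane. So their relative Jacobian is birational to $\operatorname{Sym}^g\mathbb A^2$, which is rational by a theorem of Mattuck. For odd $p$, the monodromy on $p$-torsion is $\operatorname{Sp}_{2g}(\F_p)$, by A'Campo's computation for the $A_{2g}$ singularity. Multiplication by $p$ therefore gives a rational self-map of $\PP^{2g}$ whose monodromy group has the composition factor $\operatorname{PSp}_{2g}(p)$.
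\end{example}

The groups obtained in this way from abelian fibrations have bounded rank in each dimension. This suggests the following.

\begin{conjecture}
For every projective variety $X$ there is an integer $r$ with the following property. Each composition factor of the monodromy group of a generically finite dominant rational map from $X$ is alternating, or is a section of $\GL_r(\F_p)$ for some prime $p$.
\end{conjecture}

The conjecture holds for curves by \cite{FM01}, and for surfaces by Theorem \ref{thm:main}. Our proofs of Proposition \ref{prop:key} and Theorem \ref{thm:large} are specific to surfaces, and we leave dimension $\ge3$ open.

\end{document}
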